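\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\e}{\varepsilon}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Chowla's conjecture for two norm forms]{Chowla's conjecture for products of two norm forms in function fields}
\author{Claude}
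\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F_q$ be any fixed finite field of characteristic $p\geq 5$. We prove Chowla's conjecture over $\F_q[t]$ for the product of two norm forms of arbitrary degree $n$ in the same $n$ variables: unless $F_1$ and $F_2$ are proportional, the Liouville function satisfies
\[
\sum_{\deg x_1,\dots,\deg x_n<N}\lambda(F_1(\bx)F_2(\bx))=o(q^{nN}).
\]
The forms may come from unrelated fields, and they may be shifted. In contrast with the work of Sawin and Shusterman on polynomial sequences, $q$ need not be large in terms of the characteristic or the degree.

As special cases, we obtain the two-point Chowla conjecture on curves of every genus, and the function field analogue, for the Liouville function, of a conjecture of Frantzikinakis, Klurman and Moreira on pairs of binary quadratic forms.
\end{abstract}

\maketitle

\section{Introduction and Results}

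Over the integers, the conjecture of Chowla~\cite{Chowla}, in its form for several variables, predicts that the Liouville function satisfies
\begin{align}\label{eq_chowla}
\sum_{x_1,\dots,x_n\leq X}\lambda(F(x_1,\dots,x_n))=o(X^n)
\end{align}
for every polynomial $F$ that is not a constant times a square. This is known for binary cubic forms~\cite{Hel1},~\cite{Hel2}, for products of pairwise independent linear forms~\cite{GT},~\cite{GTZ}, and for certain products of linear forms with one quadratic form~\cite{FH}. For a product of two linear polynomials in one variable, it was proved with logarithmic weights in~\cite{Tao} and without them in~\cite{OAI}. The circle method applies when the Birch rank of $F$ is exponentially large in its degree; see for instance~\cite{WY}.

Each value of a norm form is the norm of an algebraic integer, so a single norm form can be handled with Hecke $L$-functions. A product of two norm forms in the same variables is much harder, since the lattice then carries two multiplicative structures that have nothing to do with each other. Already the case of two irreducible binary quadratic forms is the subject of a conjecture of Frantzikinakis, Klurman and Moreira~\cite[Conjecture 2]{FKM}, and it is recorded in~\cite[Section 6.5.2]{Fra} as unsolved even for the Liouville function.

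In this paper we solve the problem for two norm forms of any degree over $\F_q[t]$. Let $q$ be a fixed power of a prime $p$, and put $A=\F_q[t]$ and $K=\F_q(t)$. The Liouville function $\lambda\colon K^{\times}\to\{-1,+1\}$ is the homomorphism that equals $-1$ at every irreducible polynomial and $1$ on constants. We set $\lambda(0)=0$.

\begin{defn}
A \emph{norm form of degree $n$} is a polynomial
\[
F(\bx)=c\,\Nm_{L/K}(\omega_0+\omega_1x_1+\dots+\omega_nx_n)\in K[x_1,\dots,x_n],
\]
where $c\in K^\times$, $L/K$ is a separable field extension of degree $n$ with basis $\omega_1,\dots,\omega_n$, and $\omega_0\in L$. We do not require $\omega_0=0$.
\end{defn}

\begin{thm}[Chowla's conjecture for two norm forms]\label{thm_main}
Let $p\geq 5$ and $n\geq 1$. Let $F_1,F_2\in K[x_1,\dots,x_n]$ be norm forms of degree $n$ that are not proportional. Then, as $N\to\infty$,
\begin{align*}
\sum_{\substack{\bx\in A^n\\ \deg x_1,\dots,\deg x_n<N}}\lambda(F_1(\bx)F_2(\bx))=o(q^{nN}).
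\end{align*}
Moreover, the pair $(\lambda(F_1(\bx)),\lambda(F_2(\bx)))$ takes each of the four values $(\pm1,\pm1)$ for a proportion $1/4+o(1)$ of these $\bx$.
\end{thm}

\textbf{Remarks.}
\begin{itemize}
\item The closest earlier result is that of Sawin and Shusterman~\cite{SS2}, which builds on their paper~\cite{SS1}. For odd $p$, they proved that the M\"obius function cancels along any separable polynomial of degree $k$ in one variable, provided that $q>4e^2k^2p^2$. They obtain a power saving and, for larger $q$, wide uniformity in the coefficients, so their work also bears on polynomials in several variables. However, their hypothesis excludes $\F_p$ and $\F_{p^2}$ altogether, and over any given field it excludes all large degrees. Theorem~\ref{thm_main} has neither restriction. For the different regime in which $N$ is fixed and $q\to\infty$, see~\cite{CR},~\cite{Entin}.

\item The polynomial $F_1F_2$ has degree $2n$ but only $n$ variables, so the number of terms in the sum is about the square root of the size of the values. A typical example is the ternary sextic
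\[
(x^3+ty^3+t^2z^3-3txyz)\big(x^3+(t+1)y^3+(t+1)^2z^3-3(t+1)xyz\big).
\]

\item The class of norm forms is stable under invertible affine substitutions. The theorem therefore remains true when $\bx$ is confined to a fixed residue class.

\item The proof gives no explicit rate of decay, and it does not cover characteristics $2$ and $3$. Lemma~\ref{lem_local} requires $p$ to be odd, and the bilinear estimate behind Proposition~\ref{prop_friable} is too weak when $p=3$.
\end{itemize}

An irreducible binary quadratic form is a norm form of degree $2$. We thus obtain the following analogue of the Liouville case of~\cite[Conjecture 2]{FKM}.

\begin{cor}[Two binary quadratic forms]
Let $p\geq5$, and let $Q_1,Q_2\in A[x,y]$ be quadratic forms that are irreducible over $K$ and not proportional. Then
\[
\sum_{\deg x,\,\deg y<N}\lambda(Q_1(x,y))\lambda(Q_2(x,y))=o(q^{2N}).
\]
\end{cor}

We deduce Theorem~\ref{thm_main} from a statement about the Liouville functions of the two fields. Let $L/K$ be separable of degree $n$, and let $\infty$ denote the divisor of poles of $t$ in $L$. A place is \emph{finite} if it does not occur in $\infty$. Put
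\[
\lambda_L(z)=\prod_{v\text{ finite}}(-1)^{v(z)}\quad(z\in L^\times),\qquad \lambda_L(0)=0.
\]
For a divisor $D$ of $L$, let $\cL(D)$ be its Riemann--Roch space, and write $R_N(D)=\cL(N\infty+D)$. When $D$ is effective, a \emph{$D$-cell} is a set of the form
\[
\cC=z_0+R_N(-D),\qquad z_0\in R_N(D).
\]
Thus a cell is obtained by prescribing a residue class and a bounded number of leading digits.

\begin{thm}[Two Liouville functions are uncorrelated]\label{thm_fields}
Let $p\geq5$, let $L_1,L_2$ be separable extensions of $K$ of degree $n$, and let $\iota\colon L_1\to L_2$ be a $K$-affine bijection. Assume that the polynomial functions $\Nm_{L_1/K}(z)$ and $\Nm_{L_2/K}(\iota(z))$ are not proportional. Then for every fixed effective divisor $D$ of $L_1$ we have
\[
\frac1{|\cC|}\sum_{z\in\cC}\lambda_{L_1}(z)\lambda_{L_2}(\iota(z))=o(1)
\]
as $N\to\infty$, uniformly over all $D$-cells $\cC$.
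\end{thm}

Every global function field is a separable extension of a rational one. The choice $\iota(z)=z+h$ therefore yields the two-point Chowla conjecture in every genus.

\begin{cor}[Two-point Chowla conjecture on curves]
Let $p\geq5$, let $L/K$ be finite and separable, and let $h\in L^\times$. Then
\[
\sum_{z\in\cL(N\infty)}\lambda_L(z)\lambda_L(z+h)=o(|\cL(N\infty)|).
\]
\end{cor}

\subsection{Proof ideas}

Conrad, Conrad and Gross~\cite{CCG},~\cite{CCG2} discovered that the M\"obius function is essentially periodic along inseparable polynomials. Sawin and Shusterman~\cite{SS1} exploited this by splitting their sums into classes with a fixed derivative. We likewise restrict to \emph{Frobenius lines} $\{z+\gamma s^p:s\in A\}$. On such a line, $\lambda_L$ is a product of local functions of $s$, one for each zero of the differential $d(z/\gamma)$. The resulting character sum is very short compared with its modulus, and it is in bounding such sums that \cite{SS1} and~\cite{SS2} need $q$ to be large.

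We bound the sum only when its modulus is friable (that is, free of large primes). Here the $q$-analogue of van der Corput's method, due to Heath-Brown~\cite{HB} and Graham and Ringrose~\cite{GR}, works over any field. Only a small proportion of the lines in a given direction $\gamma$ are of this kind. But we may vary $\gamma$, and averages taken along many different directions are almost orthogonal. This principle is in the spirit of the orthogonality criterion of~\cite{Katai},~\cite{BSZ} and of the concatenation theorems of~\cite{TZ}. It shows that cancellation on a positive proportion of lines, in sufficiently many directions, forces cancellation in the whole sum.

It remains to find lines on which the moduli for both fields are friable. For one field, we count friable exact differentials by a bilinear argument. Exact differentials fill a proportion $1-1/p$ of the available dimensions, so this resembles Maynard's work~\cite{May} on incomplete norm forms. For two fields, we choose $\gamma=G^{p-1}$ with $G$ squarefree. The condition of being divisible by $G$ is invisible modulo $p$th powers, so the first friability condition becomes membership in one set that does not depend on $G$. The second condition is invariant along an additional direction which moves with $G$. A second use of almost orthogonality then decouples the two conditions. The additional direction is missing only when $\iota$ is essentially a translation, and in that case the Cauchy--Schwarz inequality suffices.

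\subsection{Structure of the Paper}

Section~\ref{sec_notation} fixes notation. In Section~\ref{sec_prelim1} we give the local formula for $\lambda_L$ and the character sum estimate, and Section~\ref{sec_prelim2} contains the lemmas on directions. Friable derivatives are counted in Section~\ref{sec_friable}, and cancellation on the corresponding lines is proved in Section~\ref{sec_lines}. We prove Theorem~\ref{thm_fields} in Section~\ref{sec_corr} and deduce Theorem~\ref{thm_main} in Section~\ref{sec_norm}.

\section{Notation}\label{sec_notation}

From now on $p\geq5$, and $N$ is a large integer. Implied constants and $o(1)$ terms may depend on all objects that are held fixed as $N\to\infty$, such as fields, maps and the divisors $D,D',\dots$ defining cells. They never depend on the individual cell. We write $\E_{x\in X}$ for the average over a finite set $X$, and $\|f\|_{L^2(X)}^2=\E_{x\in X}|f(x)|^2$. The letter $P$ denotes a prime of $A$, and $|P|=q^{\deg P}$. We fix a nontrivial additive character $\psi$ of $\F_q$.

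Let $L/K$ be separable of degree $n$; its constant field may be larger than $\F_q$. A place $v$ is identified with its normalized valuation. It has completion $L_v$, maximal ideal $\fp_v$, residue field $k(v)$ and degree $\deg v=[k(v):\F_q]$. The quadratic character of $k(v)$ is $\chi_v$, and the coefficient of $v$ in a divisor $D$ is $D_v$. We use the prime ideal theorem, the finiteness of the class number, and the following consequences of the Riemann--Roch theorem (see~\cite[Chapters 5 and 6]{Rosen}). Here $\Delta$ is any divisor, $E,E'$ are effective, and $C_L$ and the implied constants depend only on $L$.
\begin{itemize}
\item[(R1)] If $\deg\Delta\geq0$, then $|\cL(\Delta)|\asymp q^{\deg\Delta}$.
\item[(R2)] If $\deg(\Delta-E)\geq C_L$, then $\cL(\Delta)/\cL(\Delta-E)\cong\bigoplus_v\fp_v^{-\Delta_v}/\fp_v^{-\Delta_v+E_v}$.
\item[(R3)] If $\deg(\Delta-E-E')\geq C_L$, then $\cL(\Delta-E)+\cL(\Delta-E')=\cL(\Delta-\min(E,E'))$.
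\end{itemize}

We write $\partial$ for the extension of $d/dt$ to $L$ and to its completions, so that $dz=\partial z\,dt$. Its kernel in $L$ is the field $L^p$ of $p$th powers, and $v(dz)\geq v(z)-1$ at every place. Note that $L$ has dimension $np$ over $K^p$, and that $L=KL^p$ by separability. A \emph{hyperplane} in $L$ always means the kernel of a nonzero $K^p$-linear map $L\to K^p$.

If $D\leq D'$, then every $D$-cell is a disjoint union of $D'$-cells. Call a sequence $(B_N)$ of subgroups of $L$ \emph{regular} if there is an effective $D$ with $R_N(-D)\subseteq B_N\subseteq R_N(D)$ for all large $N$. The space $R_N(D)$ is the intersection of a fixed fractional ideal with the dilate by $t^N$ of a fixed ball in $\prod_{v\mid\infty}L_v$. Since any two lattices are commensurable and any two norms at infinity are equivalent, we have the following facts.
\begin{itemize}
\item[(C1)] If $(e_i)$ is a $K$-basis of $L$ and $C$ is a constant, the boxes $\{\sum a_ie_i: a_i\in A,\ \deg a_i<N-C\}$ are regular. If $(e_i)$ is a $K^p$-basis, so are the boxes $\{\sum a_i^pe_i:a_i\in A,\ \deg a_i^p<N-C\}$.
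\item[(C2)] A $K$-linear bijection $L_1\to L_2$ preserves regularity. Hence a fixed $K$-affine bijection maps each $D$-cell onto a disjoint union of $D'$-cells, with $D'$ independent of $N$.
\end{itemize}

Finally, we put
\[
\e=\frac1{30p}.
\]
An element $y\in L^\times$ is called \emph{friable} if it vanishes at each member of a set of places whose degrees lie in $[\e N,2\e N]$ and add up to at least $(n-2\e)N$. This notion depends on $N$. For large $N$ it is unaffected by multiplying $y$ by a fixed element of $L^\times$.

\section{Preliminaries I: The Liouville Function on Frobenius Lines}\label{sec_prelim1}

\subsection{A local formula}

The next lemma is a version of the M\"obius periodicity of~\cite{CCG},~\cite{CCG2} and~\cite{SS1}. We derive it from Weil's product formula for quadratic Gauss sums, which has the advantage of allowing multiple zeros.

\begin{lem}[Local formula for $\lambda_L$]\label{lem_local}
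Let $\xi\in L\setminus L^p$, and let $\Sigma(\xi)$ consist of the infinite places, the poles of $\xi$ and the zeros of $d\xi$. There are functions $\theta_v\colon L_v^\times/(1+\fp_v)\to S^1$, depending on $\xi$, such that
\[
\lambda_L(\xi+s^p)=\prod_{v\in\Sigma(\xi)}\theta_v(\xi+s^p)\qquad\text{for all }s\in A.
\]
They have the following properties.
\begin{itemize}
\item[(i)] If $v(w)=0$, then $\theta_v(w)=\theta_v(1)\chi_v(w)^{v(d\xi)}$.
\item[(ii)] Let $v\in\Sigma(\xi)$ be a finite place above $P$. The function $s\mapsto\theta_v(\xi+s^p)$ on $A$ is constant if $v(\xi)<0$, and is periodic modulo $P^{v(d\xi)}$ otherwise.
\end{itemize}
\end{lem}

\begin{proof}
Define the normalized Gauss sums
\[
\fg=q^{-1/2}\sum_{x\in\F_q}\psi(x^2),\qquad \fg_v=|k(v)|^{-1/2}\sum_{x\in k(v)}\psi(\Tr_{k(v)/\F_q}x^2).
\]
The Hasse--Davenport relation states that $\fg_v=-(-\fg)^{\deg v}$. For a nonzero differential $\alpha$ of $L_v$, put $W_v(\alpha)=1$ if $v(\alpha)$ is even. If $v(\alpha)$ is odd, choose $u$ with $v(u^2\alpha)=-1$ and put $W_v(\alpha)=\chi_v(\Res_v(u^2\alpha))\fg_v$. This number is the Weil index of the function $x\mapsto\psi(\Tr\Res_v(x^2\alpha))$ on $L_v$. Weil's product formula~\cite[Proposition 5]{Weil} says that $\prod_vW_v(\alpha)=1$ for every nonzero differential $\alpha$ of $L$.

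Let $\sigma_v=-1$ for finite $v$ and $\sigma_v=1$ for infinite $v$, and set
\[
\theta_v(w)=\sigma_v^{v(w)}(-\fg)^{v(w)\deg v}\,W_v(w\,d\xi)^{-1}.
\]
This is invariant under $1+\fp_v$ and satisfies (i). Principal divisors have degree zero, so the product formula gives $\prod_v\theta_v(w)=\lambda_L(w)$ for all $w\in L^\times$.

Now take $w=\xi+s^p$, so that $dw=d\xi\neq0$, and let $v\notin\Sigma(\xi)$. Then $w$ is regular at $v$ and $v(dw)=0$, whence $v(w)\in\{0,1\}$. If $v(w)=0$, then $\theta_v(w)=1$. If $v(w)=1$, we may take $u=1/w$ above. As $dw/w$ has residue $1$, we get $W_v(w\,d\xi)=\fg_v$, and again $\theta_v(w)=1$. This proves the formula.

For (ii), if $v(\xi)<0$ then $w/\xi\in1+\fp_v$. Otherwise $e=v(d\xi)\geq1$, and $v(w)\leq v(dw)+1=e+1$ for every $s$. Changing $s$ by a multiple of $P^e$ changes $w$ by an element of valuation at least $pe>e+1$, which does not affect $\theta_v(w)$.
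\end{proof}

\subsection{Character sums with friable modulus}

We use the method of~\cite{HB} and~\cite{GR} in the following form.

\begin{lem}[The $q$-van der Corput bound]\label{lem_vdc}
Let $r\geq1$, let $P$ be prime, and let $M_1,\dots,M_r\in A$ be coprime to $P$, with $\deg M_j+\deg P\leq H$ for all $j$. Let $f_j\colon A\to\mathbb{C}$ be $1$-bounded and periodic modulo $M_j$. Let $\chi$ be the quadratic character of $A/P$, and let $R\in(A/P)[X]$ be squarefree of degree $d\geq1$. Then
\[
\E_{\deg s<H}\ \chi(R(s^p))f_1(s)\cdots f_r(s)\ll_{r,d}|P|^{-1/2^{r+1}}.
\]
\end{lem}

\begin{proof}
Let $B_j$ be the group of multiples of $M_j$ of degree less than $H$. Since $f_j$ is invariant under $B_j$, we can remove the functions $f_j$ one at a time with the Cauchy--Schwarz inequality. The $2^r$th power of the absolute value of our average is thus at most
\[
\E_{h_1\in B_1,\dots,h_r\in B_r}\E_{\deg s<H}\prod_{\omega\in\{0,1\}^r}\chi\big(R((s+\omega\cdot h)^p)\big).
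\]
By the assumptions on $M_j$, the tuple $(s,h_1,\dots,h_r)$ is uniformly distributed modulo $P$. The map $x\mapsto x^p$ is an additive bijection of $A/P$, so we may drop the exponent $p$. The polynomials $R(X+\omega\cdot h)$ are pairwise coprime unless some $(\omega-\omega')\cdot h$ with $\omega\neq\omega'$ is a difference of roots of $R$. This happens with probability $O_{r,d}(1/|P|)$. For all other $h$ their product is squarefree, and Weil's bound~\cite[Chapter 11]{IK} shows that the average over $s$ is $O_{r,d}(|P|^{-1/2})$.
\end{proof}

\section{Preliminaries II: Averaging over Directions}\label{sec_prelim2}

We say that a finite family $(\gamma_i)_{i\in I}$ in $L$ is \emph{$\eta$-spread} if no hyperplane contains $\gamma_i$ for more than $\eta|I|$ indices $i$. For a finite subgroup $U\subset L$, write $\mathcal{A}_Uf(x)=\E_{u\in U}f(x+u)$.

\begin{lem}[Almost orthogonality of directions]\label{lem_dir}
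Fix an $\eta$-spread family $(\gamma_i)_{i\in I}$ and an effective divisor $D_1$, and put $U_i=K^p\gamma_i\cap R_N(-D_1)$. For every sufficiently large fixed divisor $D_2\geq D_1$, the following holds for all large $N$. Let $X\subset L$ be a finite union of cosets of $R_N(-D_1)$, and let $f\colon X\to\mathbb{C}$ be $1$-bounded. Write $f=f^\sharp+f^\flat$, where $f^\sharp=\mathcal{A}_{R_N(-D_2)}f$. Then
\[
\E_{i\in I}\|\mathcal{A}_{U_i}f^\flat\|_{L^2(X)}\leq\eta^{1/2}.
\]
\end{lem}

\begin{proof}
After scaling each $\gamma_i$ by the $p$th power of a nonzero polynomial, we have $a^p\gamma_i\in U_i$ whenever $a\in A$ and $\deg a^p<N-C$, for a suitable constant $C$. By (C1), if $D_2$ is large enough then
\begin{align}\label{eq_span}
\sum_{i\in I'}U_i\supseteq R_N(-D_2)
\end{align}
for each of the finitely many $I'\subseteq I$ such that $(\gamma_i)_{i\in I'}$ spans $L$ over $K^p$.

We may assume that $X=R_N(-D_1)$. Every character in the Fourier expansion of $f^\flat$ is nontrivial on $R_N(-D_2)$. For such a character, let $I'$ be the set of $i$ for which it is trivial on $U_i$. By~\eqref{eq_span}, the $\gamma_i$ with $i\in I'$ lie in a hyperplane, so $|I'|\leq\eta|I|$. The operator $\mathcal{A}_{U_i}$ retains exactly the characters that are trivial on $U_i$. Hence Parseval's identity gives $\E_i\|\mathcal{A}_{U_i}f^\flat\|^2\leq\eta\|f^\flat\|^2\leq\eta$, and we conclude by the Cauchy--Schwarz inequality.
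\end{proof}

\begin{lem}[Two spread families]\label{lem_spread}
Let $\Phi\colon L\to L$ be one of the maps
\[
\Phi(G)=G^{p-1},\qquad \Phi(G)=G\,J(G^{p-1}),
\]
where $J\colon L\to L$ is $K$-linear but not $L$-linear. Fix an effective divisor $D$ and $\eta>0$. If $m$ is large enough, then $(\Phi(G))_{G\in\cG}$ is $\eta$-spread for every coset $\cG$ of $R_m(-D)$ in $L$.
\end{lem}

\begin{proof}
Let $\ell\colon L\to K^p$ be $K^p$-linear and nonzero. Then $\ell\circ\Phi$ is a polynomial of degree at most $p$ in the coordinates of $G$ over $K^p$. In a suitable fixed basis, $\cG$ is a disjoint union of product sets whose sides have $\gg q^{m/p}$ elements. If $\ell\circ\Phi$ is not the zero polynomial, the Schwartz--Zippel lemma shows that it vanishes on a proportion $O(q^{-m/p})$ of $\cG$, uniformly in $\ell$. So we assume that $\ell\circ\Phi=0$ and seek a contradiction.

For the first map, the coefficient of $\tau$ in $\Phi(1+\tau a)$ is $-a$. Hence $\ell(a)=0$ for all $a$, which is absurd.

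For the second map, the coefficient of $\tau_1\tau_2\tau_3$ in $\Phi(1+\tau_1a+\tau_2b+\tau_3c)$, where $\tau_i\in K^p$, is
\[
2\big(aJ(bc)+bJ(ca)+cJ(ab)-3J(abc)\big).
\]
Thus the form $B(a,b)=\ell(aJ(b)-J(ab))$ satisfies
\[
B(a,bc)+B(b,ca)+B(c,ab)=0.
\]
Since $J$ is $K$-linear, $B(k,\cdot)=0$ for $k\in K$. Taking $c=1$ shows that $B$ is antisymmetric, and so
\[
B(bc,a)=B(b,ca)+B(c,ba).
\]
This says that $b\mapsto B(b,\cdot)$ is a derivation of $L$ with values in the $L$-module $\mathrm{Hom}_{K^p}(L,K^p)$. It vanishes on $K$, and $L/K$ is separable, so it is zero.

Therefore $\ell$ vanishes on the additive group generated by the elements $aJ(b)-J(ab)$. This group is nonzero because $J$ is not $L$-linear. It is also an ideal of $L$, because
\[
c\big(aJ(b)-J(ab)\big)=\big(caJ(b)-J(cab)\big)-\big(cJ(ab)-J(cab)\big).
\]
Hence it equals $L$, and $\ell=0$. This is the desired contradiction.
\end{proof}

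\section{Friable Derivatives}\label{sec_friable}

In this section we show that a positive proportion of the elements of any cell have a friable derivative. It is essential for us that the proportion does not depend on $D$.

\begin{prop}[Density of friable derivatives]\label{prop_friable}
There is $\rho=\rho(L)>0$ such that, for every fixed effective divisor $D$ and every $D$-cell $\cC$,
\[
\E_{z\in\cC}1_{\partial z\textnormal{ is friable}}\geq\rho-o(1).
\]
\end{prop}

\begin{proof}
Let $S$ be the set of places occurring in $\infty$, $D$ or $\dv(dt)$, and put
\[
\Delta=N\infty+D+\sum_{v\in S}(1+|v(dt)|)v,\qquad V=\cL(\Delta),\qquad V(-E)=\cL(\Delta-E).
\]
Then $\deg\Delta=nN+O(1)$ and $\partial R_N(D)\subseteq V$. As $z$ runs over $\cC$, its derivative is uniformly distributed on a coset $y_0+\Gamma\subseteq V$, where $\Gamma=\partial R_N(-D)$.

Let $k=10pn$, so that $n/k=3\e$. Let $\fa$ and $\fb$ run over the sums of $k$ distinct places with degrees in
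\[
\Big[\Big(0.45n-\frac\e2\Big)\frac Nk,\ 0.45n\frac Nk\Big]\quad\text{and}\quad\Big[\Big(0.55n-\frac{3\e}2\Big)\frac Nk,\ (0.55n-\e)\frac Nk\Big],
\]
respectively. These two intervals are disjoint and lie in $[\e N,2\e N]$, and
\[
(n-2\e)N\leq\deg(\fa+\fb)\leq(n-\e)N.
\]
By the prime ideal theorem, $\sum_{\fa,\fb}q^{-\deg(\fa+\fb)}=c_0+o(1)$, where $c_0>0$ depends only on $n$ and $p$.

For nonzero $y\in V$, let $\nu(y)$ be the number of pairs $(\fa,\fb)$ with $y\in V(-\fa-\fb)$, and put $\nu(0)=0$. If $\nu(y)>0$, then $y$ is friable. A nonzero $y\in V$ has at most $n/\e+1$ zeros of degree at least $\e N$, so $\nu$ is bounded in terms of $n$ and $p$. It thus suffices to prove that $\nu$ has mean $c_0+o(1)$ on $y_0+\Gamma$.

For an $\F_q$-linear functional $\ell$ on $V$, put $\widehat\nu(\ell)=\E_{y\in V}\nu(y)\psi(\ell(y))$. Then
\begin{align}\label{eq_fourier}
\E_{y\in y_0+\Gamma}\nu(y)=\sum_{\ell\in\Gamma^\perp}\widehat\nu(\ell)\psi(-\ell(y_0)).
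\end{align}
Define the \emph{height} $h(\ell)$ to be the least degree of an effective divisor $E$ such that $\ell$ vanishes on $V(-E)$.

\subsection*{Step 1: Counting frequencies}
The kernel of $\partial$ on $R_N(-D)$ consists of $p$th powers of elements of $\cL(\lceil N/p\rceil\infty)$. By (R1),
\begin{align}\label{eq_all}
|\Gamma^\perp|\ll q^{nN/p}.
\end{align}
We claim that also
\begin{align}\label{eq_count}
|\{\ell\in\Gamma^\perp:h(\ell)\leq h\}|\ll N^{O(1)}q^{2h/p}\qquad(0\leq h\leq0.44nN).
\end{align}

Suppose that $\ell\in\Gamma^\perp$ vanishes on $V(-E)$, where $\deg E\leq h$. By (R2), $\ell$ is a sum of functionals $\ell_v$ on the spaces $\fp_v^{-\Delta_v}/\fp_v^{-\Delta_v+E_v}$, with $v$ in the support of $E$. Write $N\infty-D=\sum a_vv$. Since $2h\leq0.88nN$, (R2) also lets us prescribe the image of an element of $R_N(-D)$ in $\fp_v^{-a_v}/\fp_v^{-a_v+E_v+1}$ at all these places at once. Such an image determines the derivative modulo $\fp_v^{-\Delta_v+E_v}$. Hence each $\ell_v$ separately vanishes on $\partial\fp_v^{-a_v}$.

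Write $L_v=k(v)((\pi))$. The domain of $\ell_v$ is the direct sum of the lines $k(v)\pi^{j-1}\partial\pi$, where $j$ runs through $E_v$ consecutive integers. These are $1,\dots,E_v$ if $v\notin S$, and they start at $-a_v-O(1)$ if $v\in S$. When $p\nmid j$ and $j\geq-a_v$, the functional $\ell_v$ vanishes on the $j$th line, because $c\pi^{j-1}\partial\pi=\partial(c\pi^j/j)$.

It follows that for given $E$ there are $\ll q^{h/p}$ possibilities for $\ell$. It also follows that for $v\notin S$ we may lower $E_v$ to the nearest multiple of $p$. There are $\ll N^{O(1)}q^{h/p}$ divisors of the resulting shape, and~\eqref{eq_count} is proved.

\subsection*{Step 2: Frequencies of small height}
We have $|V(-\fa-\fb)|=|V|q^{-\deg(\fa+\fb)}$ by (R2), and there are $\ll q^{(n-\e)N}$ pairs $(\fa,\fb)$. Taking into account the omitted term $y=0$, we obtain
\[
\widehat\nu(\ell)=\sum_{\fa,\fb}q^{-\deg(\fa+\fb)}1_{\ell(V(-\fa-\fb))=0}+O(q^{-\e N}).
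\]
In particular, $\widehat\nu(0)=c_0+o(1)$. If $\deg E\leq\e N/2$, then $E$ and $\fa+\fb$ have disjoint supports, and (R3) gives $V(-E)+V(-\fa-\fb)=V$. Therefore
\begin{align}\label{eq_small}
\widehat\nu(\ell)\ll q^{-\e N}\qquad(\ell\neq0,\ h(\ell)\leq\e N/2).
\end{align}

\subsection*{Step 3: A bilinear bound}
We claim that for every $\ell$,
\begin{align}\label{eq_bilinear}
\widehat\nu(\ell)\ll N^{O(1)}q^{-\frac12\min(h(\ell),\,0.44nN)}.
\end{align}
The divisors $\fa$ fall into $O(N)$ linear equivalence classes. Consider one class, with representative $\Delta'$. For each $\fa$ in it, choose $a\in\cL(\Delta')$ with $\dv a+\Delta'=\fa$. Then $V(-\fa)=a\,\cL(\Delta-\Delta')$. As $\fa$ and $\fb$ have disjoint supports, the element $ab$ lies in $V(-\fb)$ if and only if $b\in\cL(\Delta-\Delta'-\fb)$, a condition on $b$ alone. The contribution of the class to $\widehat\nu(\ell)$ is thus
\[
\frac1{|V|}\sum_{a\in\cL(\Delta')}\sum_{b\in\cL(\Delta-\Delta')}\alpha(a)\beta(b)\psi(\ell(ab))
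\]
with bounded coefficients $\alpha,\beta$. By the Cauchy--Schwarz inequality and (R1), this is $\ll q^{-r/2}$, where $r$ is the rank of the bilinear form $\ell(ab)$.

If $r=\dim\cL(\Delta')$, then $r\geq0.44nN$. Otherwise the left kernel $Y\subseteq\cL(\Delta')$ of the form is nonzero and has codimension $r$. Pick $0\neq a_1\in Y$ and put $E_1=\dv a_1+\Delta'$. There is a place $v_0$ of degree $O(\log N)$ outside the support of $E_1$. Counting dimensions, we find $0\neq a_2\in Y$ with
\[
E_2:=\dv a_2+\Delta'\geq\Big\lfloor\frac{\dim Y-1}{\deg v_0}\Big\rfloor v_0.
\]
Since $\dim Y=\deg\Delta'-r+O(1)$, we have $\deg\min(E_1,E_2)\leq r+O(\log N)$. Now $\ell$ vanishes on $a_i\cL(\Delta-\Delta')=V(-E_i)$ for $i=1,2$, and $\deg(E_1+E_2)\leq0.9nN$. By (R3), it vanishes on $V(-\min(E_1,E_2))$. Hence $r\geq h(\ell)-O(\log N)$, which proves~\eqref{eq_bilinear}.

\subsection*{Step 4: Summation}
Combining \eqref{eq_all}--\eqref{eq_bilinear}, we see that the terms with $\ell\neq0$ contribute to~\eqref{eq_fourier} at most
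\[
N^{O(1)}\Big(q^{\e N/p-\e N}+\sum_{h>\e N/2}q^{(2/p-1/2)h}+q^{(1/p-0.22)nN}\Big).
\]
This is $o(1)$, since $p\geq5$.
\end{proof}

\section{Cancellation on Friable Lines}\label{sec_lines}

We now adopt the hypotheses of Theorem~\ref{thm_fields}. Let $\iota_0$ be the linear part of $\iota$, and put
\[
\phi(z)=\lambda_{L_1}(z)\lambda_{L_2}(\iota(z)).
\]
For a direction $\gamma\in L_1^\times$, define
\begin{align}\label{eq_weight}
\xi_1=\frac z\gamma,\qquad\xi_2=\frac{\iota(z)}{\iota_0(\gamma)},\qquad w_\gamma(z)=1_{\partial\xi_1\text{ is friable}}\cdot1_{\partial\xi_2\text{ is friable}}.
\end{align}
Replacing $z$ by $z+\gamma s^p$ with $s\in K$ adds $s^p$ to both $\xi_1$ and $\xi_2$. In particular, $w_\gamma$ is invariant under translation by $K^p\gamma$.

\begin{prop}[Cancellation in one direction]\label{prop_line}
Fix $\gamma\in L_1^\times$ and an effective divisor $D$. Then $\E_{z\in\cC}\phi(z)w_\gamma(z)=o(1)$ for every $D$-cell $\cC$.
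\end{prop}

\begin{proof}
Let $H=\lfloor N/(2p)\rfloor=\lfloor15\e N\rfloor$. Multiplying $\gamma$ by the $p$th power of a fixed nonzero polynomial does not change $w_\gamma$ for large $N$. We may therefore assume that $\gamma s^p\in R_N(-D)$ for all $s\in A$ with $\deg s<H$. The average in question is then $\pm\E_{z\in\cC}w_\gamma(z)\mathcal{S}(z)$, where
\[
\mathcal{S}(z)=\E_{\deg s<H}\lambda_{L_1}(\xi_1+s^p)\lambda_{L_2}(\xi_2+s^p).
\]
We first discard $o(|\cC|)$ values of $z$, and then show that $\mathcal{S}(z)=o(1)$ for all remaining $z$ with $w_\gamma(z)=1$.

\subsection*{Step 1: Exceptional points}
Consider the polynomial
\[
\Pi_z(X)=\Nm_{L_1/K}(X+\xi_1)\,\Nm_{L_2/K}(X+\xi_2).
\]
Its $2n$ roots are the conjugates of $-\xi_1$ and $-\xi_2$. They are affine functions of the $K$-coordinates of $z$, and these functions are distinct. Indeed, two conjugates of the same $\xi_i$ have different linear parts. If a conjugate of $\xi_1$ were identical to a conjugate of $\xi_2$, then multiplying over the Galois orbit would give $\Nm_{L_1/K}(\xi_1)=\Nm_{L_2/K}(\xi_2)$ identically, contrary to hypothesis. Thus $\disc\Pi_z$ is a fixed nonzero polynomial in the coordinates of $z$.

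Call $z$ \emph{exceptional} if one of the following holds.
\begin{itemize}
\item[(a)] We have $v(\xi_i)\geq v(t^{pH})$ for some $i$ and some infinite place $v$ of $L_i$.
\item[(b)] There is a place $v$ of $L_1$ of degree in $[\e N,2\e N]$, lying above a prime $P$, such that $v(\partial\xi_1)\geq1$, and either $v(\partial\xi_1)\geq2$ or $\disc\Pi_z\equiv0\pmod P$.
\end{itemize}

By (C2), $\xi_i$ is uniformly distributed on a union of $D'$-cells for some fixed $D'$. Since $pH\leq N/2$, the inequality in (a) confines $\xi_i$, within each such cell, to one coset of $R_N(-D'-\lfloor N/3\rfloor v)$. By (R2), the probability of (a) is $O(q^{-N/3})$.

In (b) we have $\e N/n\leq\deg P\leq2\e N$. For large $N$, the prime $P$ is therefore unramified in $L_1$ and $L_2$ and coprime to all the fixed data, and $\xi_1,\xi_2$ are integral above $P$. By (R2), $\xi_1$ is uniformly distributed modulo $P^3$. Write $\xi_1\equiv x_0+x_1P+x_2P^2$, and note that $2$ and $\partial P$ are units modulo $P$. It follows that $\xi_1$, $\partial\xi_1$ and $\partial^2\xi_1$ are independent and uniformly distributed modulo $P$.

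If $v(\partial\xi_1)\geq2$, then both $\partial\xi_1$ and $\partial^2\xi_1$ vanish at $v$. The congruence $\disc\Pi_z\equiv0$ depends only on $\xi_1$ modulo $P$, and it has probability $O(1/|P|)$ by the Schwartz--Zippel lemma. So the probability of (b) is
\[
\ll\sum_{\e N\leq\deg v\leq2\e N}q^{-\deg v}q^{-\e N/n}\ll q^{-\e N/n}.
\]

\subsection*{Step 2: The remaining points}
Suppose that $z$ is not exceptional and that $w_\gamma(z)=1$. We apply Lemma~\ref{lem_local} to $\xi_1$ and $\xi_2$. As (a) fails, the factors at the infinite places are constant for $\deg s<H$. Collecting the factors above each prime, we get
\[
|\mathcal{S}(z)|=\Big|\E_{\deg s<H}\prod_P\Theta_P(s)\Big|,\qquad\Theta_P(s)=\prod_{i=1,2}\ \prod_{v\in\Sigma(\xi_i),\ v\mid P}\theta_v(\xi_i+s^p).
\]

The divisor of poles of $d\xi_i$ has degree at most $nN+O(1)$, and hence so does its divisor of zeros. By friability, the latter is a sum of distinct places of degree at most $2\e N$ and an effective divisor of degree at most $2\e N+O(1)$. Thus $v(d\xi_i)\deg v\leq5\e N$ for every $v$. By Lemma~\ref{lem_local}(ii), each $\Theta_P$ is periodic modulo a power of $P$ of degree at most $5\e N$, and the degrees of these periods add up to at most $2nN+O(1)$.

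Choose a zero $v_0$ of $\partial\xi_1$ with degree in $[\e N,2\e N]$. Let $P_0$ be the prime below it, and let $\chi$ be the quadratic character modulo $P_0$. As (b) fails, $v_0(d\xi_1)=1$ and $\Pi_z$ is squarefree modulo $P_0$. The reduction of $\Pi_z$ is the product of the polynomials
\[
\Pi_v(X)=\Nm_{k(v)/(A/P_0)}(X+\xi_i),
\]
taken over $i=1,2$ and the places $v$ of $L_i$ above $P_0$. Let $R$ be the product of those $\Pi_v$ for which $v(d\xi_i)$ is odd. Then $R$ is squarefree, and it is nonconstant because $\Pi_{v_0}\mid R$. Since $\chi_v$ is the composition of $\chi$ with the norm, Lemma~\ref{lem_local}(i) gives
\[
\Theta_{P_0}(s)=c\,\chi(R(s^p))
\]
for a constant $c\in S^1$, except on the at most $2n$ classes modulo $P_0$ where $\Pi_z(s^p)\equiv0$. These classes contribute $O(1/|P_0|)$ to $\mathcal{S}(z)$.

Group the periods of the other functions $\Theta_P$ greedily into moduli $M_1,\dots,M_r$ of degree at most $10\e N$. All but the last have degree greater than $5\e N$, so $r\ll n/\e$. We have $\deg M_j+\deg P_0\leq12\e N\leq H$. Lemma~\ref{lem_vdc} now yields $\mathcal{S}(z)\ll|P_0|^{-1/2^{r+1}}$, which is $o(1)$ because $\deg P_0\geq\e N/n$.
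\end{proof}

\section{Correlations of Two Liouville Functions}\label{sec_corr}

In this section we prove Theorem~\ref{thm_fields}. We write $L=L_1$, and we let $\rho_i=\rho(L_i)\leq1$ be the constants of Proposition~\ref{prop_friable}.

\subsection{Reduction to two cases}

For $\zeta\in L_2$, let $J_\zeta(z)=\iota_0^{-1}(\zeta\,\iota_0(z))$. This is a $K$-linear map $L\to L$. Suppose that $J_\zeta$ is $L$-linear for every $\zeta\in L_2^p$. Since $L_2=KL_2^p$, the same is then true for every $\zeta\in L_2$. Hence $\sigma(\zeta)=J_\zeta(1)$ defines a $K$-isomorphism of fields $\sigma\colon L_2\to L$, and
\[
\iota(z)=\iota_0(1)\,\sigma^{-1}(z+h)
\]
for some $h\in L$. The hypothesis on norms forces $h\neq0$, and so $\phi(z)=\pm\lambda_L(z/h)\lambda_L(z/h+1)$. By (C2) we may take $z/h$ as the variable. We can thus assume that one of the following holds.
\begin{itemize}
\item[]\textbf{Case 1.} $L_2=L$ and $\iota(z)=z+1$.
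\item[]\textbf{Case 2.} There is $\zeta\in L_2^p$ for which $J=J_\zeta$ is not $L$-linear.
\end{itemize}
In both cases we have the following key proposition.

\begin{prop}[Many friable lines in many directions]\label{prop_many}
Let $0<\eta<1$, and let $D_0$ be an effective divisor. There are a divisor $D\geq D_0$ and an $\eta$-spread family $(\gamma_G)_{G\in\cG}$ in $L^\times$, both independent of $N$, such that for every $D$-cell $\cC$,
\[
\E_{G\in\cG}\E_{z\in\cC}w_{\gamma_G}(z)\geq\rho_1\rho_2-2\eta^{1/2}-o(1).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm_fields} assuming Proposition~\ref{prop_many}]
Put
\[
M(D)=\limsup_{N\to\infty}\ \max_{\cC\text{ a $D$-cell}}|\E_{z\in\cC}\phi(z)|,\qquad M=\sup_DM(D)\leq1.
\]
We must show that $M=0$. Let $\eta$ and $D_0$ be given, and take $D$ and $(\gamma_G)$ from Proposition~\ref{prop_many}. Note that $M(D_0)\leq M(D)$. Put $w=\E_{G\in\cG}w_{\gamma_G}$, so that $0\leq w\leq1$.

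On a $D$-cell $\cC$, write $\phi=\phi^\sharp+\phi^\flat$ as in Lemma~\ref{lem_dir}, applied to the family $(\gamma_G)$ with $D_1=D$. The functions $\phi$ and $\phi^\sharp$ have the same mean, so
\[
\E_\cC\phi=\E_\cC\phi^\sharp(1-w)+\E_\cC\phi w-\E_\cC\phi^\flat w.
\]
Each value of $\phi^\sharp$ is the mean of $\phi$ on a $D_2$-cell, whence $|\phi^\sharp|\leq M+o(1)$. The first term on the right is therefore at most $M(1-\rho_1\rho_2+2\eta^{1/2})+o(1)$ in absolute value. The second term is $o(1)$ by Proposition~\ref{prop_line}. Since $w_{\gamma_G}$ is invariant under $U_G=K^p\gamma_G\cap R_N(-D)$, the third term is bounded by
\[
\E_{G\in\cG}\|\mathcal{A}_{U_G}\phi^\flat\|_{L^2(\cC)}\leq\eta^{1/2}.
\]
Thus $M(D_0)\leq M(1-\rho_1\rho_2)+3\eta^{1/2}$. Letting $\eta\to0$ and taking the supremum over $D_0$, we obtain $M\leq M(1-\rho_1\rho_2)$. Hence $M=0$.
\end{proof}

The rest of the section is devoted to the proof of Proposition~\ref{prop_many}.

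\subsection{The choice of directions}

Choose $D\geq D_0$ so that its support $S$ contains the infinite places and satisfies $\sum_{v\notin S}q^{-2\deg v}<\eta/2$. Let $u\in A$ be a large power of a prime that lies below no place of $S$. Put $m=\deg u^p$ and
\[
\cG=u^p+R_m(-2D),\qquad\gamma_G=G^{p-1}.
\]
Every $G\in\cG$ has the same valuation as $u^p$ at each place of $S$. Hence $G\neq0$ and
\[
\dv G=Z_G-m\infty,
\]
where $Z_G$ is effective and supported outside $S$. We call $G$ \emph{squarefree} if no place occurs in $Z_G$ more than once.

Let $v\notin S$. The proportion of $G\in\cG$ with $Z_G\geq2v$ is zero if $2\deg v>nm$. Otherwise it is $\ll_Dq^{-2\deg v}$ by (R1), and by (R2) it equals $q^{-2\deg v}$ once $m$ is large in terms of $v$ and $D$. By dominated convergence, all but at most $\eta|\cG|$ elements of $\cG$ are squarefree when $m$ is large.

We fix $u$ so large that this holds, and so large that Lemma~\ref{lem_spread} makes $(\gamma_G)$ an $\eta$-spread family. In Case 2 we require the same of the family
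\[
\delta_G=G\,J(G^{p-1}).
\]
All of these objects are now fixed, and we let $N\to\infty$.

Let $\cC=z_0+R_N(-D)$ be a $D$-cell, and put
\[
\cC^*=u^pz_0+R_{N+m}(-D),\qquad \Omega=L^p\cap R_{N+m}(-D).
\]
The point of the next lemma is that $\cC^*$ does not depend on $G$.

\begin{lem}[Removing divisibility by $G$]\label{lem_remove}
For every $G\in\cG$ we have $G\cC\subseteq\cC^*$. If $G$ is squarefree and $f\colon\cC^*\to\mathbb{C}$ is invariant under translation by $\Omega$, then
\[
\E_{z\in\cC}f(Gz)=\E_{x\in\cC^*}f(x).
\]
\end{lem}

\begin{proof}
As $G-u^p\in R_m(-2D)$ and $z_0\in R_N(D)$, we have $(G-u^p)z_0\in R_{N+m}(-D)$. Moreover $G\,R_N(-D)=R_{N+m}(-D-Z_G)$. So $G\cC$ is a coset of this last group inside $\cC^*$, and it remains to show that
\[
R_{N+m}(-D-Z_G)+\Omega=R_{N+m}(-D)
\]
when $G$ is squarefree. The quotient $R_{N+m}(-D)/R_{N+m}(-D-Z_G)$ is then the product of the finite fields $k(v)$ with $v$ in $Z_G$. By (R2), the space $R_{\lfloor N/p\rfloor}(-D)$ maps onto this product. The $p$th powers of its elements lie in $\Omega$, and they also map onto the product, because $x\mapsto x^p$ is a bijection of each $k(v)$.
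\end{proof}

For $x\in L$, let $T(x)=1_{\partial x\text{ is friable}}$. This function is invariant under translation by $L^p$. For $\gamma=\gamma_G$ we have $\xi_1=Gz/G^p$, and so $\partial\xi_1=\partial(Gz)/G^p$. Hence, for large $N$, the first factor of $w_{\gamma_G}(z)$ in~\eqref{eq_weight} is $T(Gz)$.

If $D_2\geq D+m\infty$, then $\cC^*$ is a disjoint union of $D_2$-cells. By Proposition~\ref{prop_friable}, for any such fixed $D_2$ we have
\begin{align}\label{eq_Tsharp}
\mathcal{A}_{R_N(-D_2)}T(x)\geq\rho_1-o(1)\qquad\text{for all }x\in\cC^*.
\end{align}

\subsection{Proof of Proposition~\ref{prop_many} in Case 1}

Write $G=u^p+b$ with $b\in R_m(-2D)$. Here $\xi_2=(Gz+G)/G^p$, so that
\[
w_{\gamma_G}(z)=T(Gz)T(Gz+G)=T(Gz)T(Gz+b).
\]
If $G$ is squarefree, Lemma~\ref{lem_remove} gives $\E_{z\in\cC}w_{\gamma_G}(z)=\E_{x\in\cC^*}T(x)T(x+b)$. The set $\cC^*$ is invariant under the group $R_m(-2D)$. Hence, by the Cauchy--Schwarz inequality and~\eqref{eq_Tsharp},
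\[
\E_{b\in R_m(-2D)}\E_{x\in\cC^*}T(x)T(x+b)=\|\mathcal{A}_{R_m(-2D)}T\|^2_{L^2(\cC^*)}\geq(\E_{\cC^*}T)^2\geq\rho_1^2-o(1).
\]
The elements $G$ that are not squarefree contribute at most $\eta$ to the left-hand side. Since $\rho_2=\rho_1$ in this case, the proposition follows. \qed

\subsection{Proof of Proposition~\ref{prop_many} in Case 2}

Write $w_{\gamma_G}(z)=T(Gz)T_G(z)$, where $T_G$ is the second factor in~\eqref{eq_weight}. The map $z\mapsto\xi_2$ is a fixed $K$-affine bijection $L\to L_2$. By (C2) and Proposition~\ref{prop_friable},
\begin{align}\label{eq_TG}
\E_{z\in\cC}T_G(z)\geq\rho_2-o(1).
\end{align}
Adding $s^pJ(\gamma_G)$ to $z$, where $s\in K$, adds $s^p\zeta\in L_2^p$ to $\xi_2$. Thus $T_G$ is invariant under translation by
\[
K^pJ(\gamma_G)=G^{-1}K^p\delta_G.
\]

We apply Lemma~\ref{lem_dir} to the function $T$ on $X=\cC^*$, with the family $(\delta_G)$, with $D_1=D+\sum_{G\in\cG}Z_G$, and with $D_2\geq D+m\infty$. This gives a decomposition $T=T^\sharp+T^\flat$. By~\eqref{eq_Tsharp} and~\eqref{eq_TG}, for every $G\in\cG$ we have
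\[
\E_{z\in\cC}T^\sharp(Gz)T_G(z)\geq\rho_1\rho_2-o(1).
\]

To treat $T^\flat$, let $U_G'=K^p\delta_G\cap R_N(-D_1)$. Then $U_G'\subseteq R_{N+m}(-D-Z_G)=G\,R_N(-D)$. So translation by $G^{-1}U_G'$ preserves both $\cC$ and $T_G$, and consequently
\[
\E_{z\in\cC}T^\flat(Gz)T_G(z)=\E_{z\in\cC}(\mathcal{A}_{U_G'}T^\flat)(Gz)\,T_G(z).
\]
The function $\mathcal{A}_{U_G'}T^\flat$ is $\Omega$-invariant, because $T$ is and because averaging commutes with translations. If $G$ is squarefree, Lemma~\ref{lem_remove} therefore bounds the absolute value of the last expression by
\[
\E_{x\in\cC^*}|\mathcal{A}_{U_G'}T^\flat(x)|\leq\|\mathcal{A}_{U_G'}T^\flat\|_{L^2(\cC^*)}.
\]
By Lemma~\ref{lem_dir}, the average of this norm over $G\in\cG$ is at most $\eta^{1/2}$. Discarding the nonnegative terms in which $G$ is not squarefree, we conclude that
\[
\E_{G\in\cG}\E_{z\in\cC}w_{\gamma_G}(z)\geq(1-\eta)\rho_1\rho_2-\eta^{1/2}-o(1).
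\]
This completes the proof of Proposition~\ref{prop_many}, and with it that of Theorem~\ref{thm_fields}. \qed

\section{Chowla's Conjecture for Two Norm Forms}\label{sec_norm}

To pass from $\lambda_L$ to $\lambda\circ\Nm_{L/K}$, let $f_v$ be the residue degree of a finite place $v$ over the prime below it. For $z\in L^\times$ we have
\begin{align}\label{eq_kappa}
\lambda(\Nm_{L/K}z)=\prod_{v\text{ finite}}(-1)^{f_vv(z)}=\lambda_L(z)\kappa_L(z),\qquad\kappa_L(z):=\prod_{\substack{v\text{ finite}\\ f_v\text{ even}}}(-1)^{v(z)}.
\end{align}
We set $\kappa_L(0)=0$. The correction factor $\kappa_L$ is almost periodic, in the following sense.

\begin{lem}[Places of even residue degree]\label{lem_kappa}
Fix an effective divisor $D$ and $\eta>0$. There is a divisor $D'\geq D$ such that, for large $N$, the function $\kappa_L$ agrees with a $1$-bounded, $R_N(-D')$-invariant function on all but a proportion $\eta$ of each $D$-cell.
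\end{lem}

\begin{proof}
Let $v$ be a finite place outside the support of $D$. By (R1), the nonzero $z$ with $v(z)\neq0$ make up a proportion $\ll_Dq^{-\deg v}$ of any $D$-cell. Furthermore,
\[
\sum_{f_v\geq2}q^{-\deg v}\leq n\sum_P|P|^{-2}<\infty.
\]
Outside a proportion $\eta/2$ of the cell, we may therefore restrict the product defining $\kappa_L$ to a fixed finite set of places. By (R2), if $j$ is a large constant, then $v(z)<j$ at all of these places outside a further proportion $\eta/2$. Finally, $\min(v(z),j)$ is invariant under $R_N(-D')$ as soon as $D'_v\geq j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Write $F_i(\bx)=c_i\Nm_{L_i/K}(z_i(\bx))$, where $z_i\colon K^n\to L_i$ is an affine bijection, and put $\iota=z_2\circ z_1^{-1}$. Since $F_1$ and $F_2$ are not proportional, $\iota$ satisfies the hypothesis of Theorem~\ref{thm_fields}. Let $B_N$ be the set of $\bx\in A^n$ whose coordinates have degree less than $N$. By (C1), the set $z_1(B_N)$ is a disjoint union of $D$-cells for some fixed $D$. By~\eqref{eq_kappa}, with $z=z_1(\bx)$ we have
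\[
\lambda(F_1(\bx)F_2(\bx))=\lambda(c_1c_2)\cdot\lambda_{L_1}(z)\lambda_{L_2}(\iota(z))\cdot\kappa_{L_1}(z)\kappa_{L_2}(\iota(z)).
\]

Let $\eta>0$. We apply Lemma~\ref{lem_kappa} in both fields and use (C2). This gives a fixed $D'\geq D$ such that $\kappa_{L_1}(z)\kappa_{L_2}(\iota(z))$ agrees, outside a proportion $2\eta$ of $z_1(B_N)$, with a $1$-bounded function that is constant on $D'$-cells. Applying Theorem~\ref{thm_fields} on each $D'$-cell, we obtain
\[
|\E_{\bx\in B_N}\lambda(F_1(\bx)F_2(\bx))|\leq4\eta+o(1).
\]
As $\eta$ is arbitrary, the first assertion follows.

For the second assertion, fix a finite set $\mathcal{H}\subset A^n$. A norm form has exactly one zero in $K^n$, so the norm forms $F_i(\bx+\mathbf{h})$ with $\mathbf{h}\in\mathcal{H}$ are pairwise non-proportional. For large $N$, the set $B_N$ is invariant under translation by $\mathcal{H}$. The Cauchy--Schwarz inequality and the first assertion then give
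\[
|\E_{\bx\in B_N}\lambda(F_i(\bx))|^2\leq\E_{\bx\in B_N}|\E_{\mathbf{h}\in\mathcal{H}}\lambda(F_i(\bx+\mathbf{h}))|^2\leq\frac1{|\mathcal{H}|}+o(1).
\]
Hence $\lambda(F_1)$ and $\lambda(F_2)$ also have mean $o(1)$. Averaging $\frac14(1\pm\lambda(F_1))(1\pm\lambda(F_2))$ over $B_N$ shows that each sign pattern has density $1/4+o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler. Disjointness of Moebius from horocycle flows. In \emph{From Fourier Analysis and Number Theory to Radon Transforms and Geometry}, pages 67--83. Springer, 2013.

\bibitem{CR} D. Carmon and Z. Rudnick. The autocorrelation of the M\"obius function and Chowla's conjecture for the rational function field. \emph{Q. J. Math.}, 65:53--61, 2014.

\bibitem{Chowla} S. Chowla. \emph{The Riemann Hypothesis and Hilbert's Tenth Problem}. Gordon and Breach, 1965.

\bibitem{CCG} B. Conrad, K. Conrad and R. Gross. Prime specialization in genus 0. \emph{Trans. Amer. Math. Soc.}, 360:2867--2908, 2008.

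\bibitem{CCG2} B. Conrad, K. Conrad and R. Gross. Prime specialization in higher genus II. Preprint.

\bibitem{Entin} A. Entin. On the Bateman--Horn conjecture for polynomials over large finite fields. \emph{Compos. Math.}, 152:2525--2544, 2016.

\bibitem{Fra} N. Frantzikinakis. Partition regularity of homogeneous quadratics: Current trends and challenges. arXiv:2411.17523.

\bibitem{FH} N. Frantzikinakis and B. Host. Higher order Fourier analysis of multiplicative functions and applications. \emph{J. Amer. Math. Soc.}, 30:67--157, 2017.

\bibitem{FKM} N. Frantzikinakis, O. Klurman and J. Moreira. Partition regularity of generalized Pythagorean pairs. arXiv:2407.08360.

\bibitem{GR} S. W. Graham and C. J. Ringrose. Lower bounds for least quadratic nonresidues. In \emph{Analytic Number Theory (Allerton Park, 1989)}, pages 269--309. Birkh\"auser, 1990.

\bibitem{GT} B. Green and T. Tao. The M\"obius function is strongly orthogonal to nilsequences. \emph{Ann. of Math. (2)}, 175:541--566, 2012.

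\bibitem{GTZ} B. Green, T. Tao and T. Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math. (2)}, 176:1231--1372, 2012.

\bibitem{HB} D. R. Heath-Brown. Hybrid bounds for Dirichlet $L$-functions. \emph{Invent. Math.}, 47:149--170, 1978.

\bibitem{Hel1} H. A. Helfgott. The parity problem for reducible cubic forms. \emph{J. London Math. Soc. (2)}, 73:415--435, 2006.

\bibitem{Hel2} H. A. Helfgott. The parity problem for irreducible cubic forms. arXiv:math/0501177.

\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem{Katai} I. K\'atai. A remark on a theorem of H. Daboussi. \emph{Acta Math. Hungar.}, 47:223--225, 1986.

\bibitem{May} J. Maynard. Primes represented by incomplete norm forms. \emph{Forum Math. Pi}, 8:e3, 2020.

\bibitem{OAI} OpenAI. Ordinary two-point correlations of multiplicative functions. Preprint, github.com/openai/math, 2026.

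\bibitem{Rosen} M. Rosen. \emph{Number Theory in Function Fields}. Springer, 2002.

\bibitem{SS1} W. Sawin and M. Shusterman. On the Chowla and twin primes conjectures over $\F_q[T]$. \emph{Ann. of Math. (2)}, 196:457--506, 2022.

\bibitem{SS2} W. Sawin and M. Shusterman. M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields. \emph{Invent. Math.}, 229:751--927, 2022.

\bibitem{Tao} T. Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. \emph{Forum Math. Pi}, 4:e8, 2016.

\bibitem{TZ} T. Tao and T. Ziegler. Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors. \emph{Discrete Anal.}, Paper No. 13, 2016.

\bibitem{WY} B. Wang and D. Yang. Dynamical Chowla conjecture for polynomials of several variables. arXiv:2610.34912.

\bibitem{Weil} A. Weil. Sur certains groupes d'op\'erateurs unitaires. \emph{Acta Math.}, 111:143--211, 1964.

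\end{thebibliography}

\end{document}
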